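\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\BC}{\mathbb C}\newcommand{\BZ}{\mathbb Z}\newcommand{\BO}{\mathbb O}
\newcommand{\BP}{\mathbb P}\newcommand{\bF}{\mathbf F}\newcommand{\bO}{\mathbf O}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}\newcommand{\fu}{\mathfrak u}
\newcommand{\fE}{\mathfrak E}\newcommand{\CC}{\mathcal C}\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}\newcommand{\CQ}{\mathcal Q}\newcommand{\CS}{\mathcal S}
\newcommand{\tO}{\widetilde{\BO}}\newcommand{\Waff}{W_{\rm aff}}
\DeclareMathOperator{\Gr}{Gr}\DeclareMathOperator{\Fl}{Fl}\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Sym}{Sym}
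\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Whit}{Whit}\DeclareMathOperator{\Sat}{Sat}
\DeclareMathOperator{\IC}{IC}\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\ch}{ch}

\begin{document}

\title[Cohomology of small quantum groups]{Cohomology of small quantum groups and the twisted Satake equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the cohomology ring of the small quantum group at a root of unity $\zeta$ of any order, apart from $\zeta^2=1$ and a few very small orders in the non simply laced types. It is the ring of functions on a finite cover of a nilpotent orbit of the Frobenius dual group. Even orders and bad primes are included, and the proof is uniform in the type.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The cohomology ring}
This paper is about the cohomology ring $R$ of the small quantum group at a root of unity $\zeta$. When the order of $\zeta$ is odd and exceeds the Coxeter number, Ginzburg and Kumar~\cite{gk} identified $R$ with the ring of functions on the nilpotent cone. A geometric interpretation was given in~\cite{abg}.

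Bendel, Nakano, Parshall and Pillen~\cite{bnpp} went below the Coxeter number. They assume that the order is odd, is not a bad prime, and is prime to $3$ in type $G_2$. They find the graded character of $R$, and in most cases they identify $R$ with the coordinate ring of a Richardson orbit closure. Their proof goes type by type and uses a computer. Finite generation is known in much greater generality~\cite{aapw}. To our knowledge, below the Coxeter number $R$ has remained unknown for even orders and for bad primes.

We treat all these cases together. Let $H$ be the target of the quantum Frobenius, with Lie algebra $\fh$. Let $\rho$ be the half-sum of the positive roots of the quantum group, viewed as a rational weight of $H$. Theorem~\ref{main} states that
\[R\cong\BC[H/K],\]
where $H/K$ is a finite cover of a nilpotent orbit $\BO\subset\fh^*$. The closure of $\BO$ is the associated variety of the maximal ideal of $U(\fh)$ with infinitesimal character $\rho$. The cover is characterized by the formula
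\[\dim V^K=\sum_{w\in W}(-1)^w\dim V_{\rho-w\rho},\qquad V\in\Rep(H).\]
In particular, $R$ is a normal domain with no odd part. The orbit need not be Richardson. For $E_8$ at the bad primes $3$ and $5$ it is rigid.

\subsection{The method}
We follow an idea of Braverman, Finkelberg and Travkin~\cite{bft}. They study a category of twisted $D$-modules on the affine Grassmannian through the de-equivariantized Ext algebra of its unit object, formed using the twisted Satake equivalence. Purity yields an injectivity statement, and invariant theory then identifies the algebra. We apply this scheme to the twisted Whittaker category at a rational level. By a theorem of Gaitsgory and Lysenko~\cite{gl}, the resulting algebra is $R$, up to a cocycle.

Two things have to change. In~\cite{bft} the Ext groups are embedded into modules over equivariant cohomology, but our unit object has no equivariant parameters. We prove instead that the multiplication of multiplicity spaces is injective (\S\ref{inj}). Also, in~\cite{bft} the expected algebra and its generators are known beforehand, whereas here they are not. We show that injectivity, together with a similar statement for three factors, forces the algebra to be the full ring of functions on a homogeneous space (\S\ref{inv}).

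The splitting of long exact sequences by parity or purity goes back to~\cite{g,cps}. The parity argument in \S\ref{parity} adapts Lusztig's calculus of monodromic sheaves~\cite{lu,ly}. Lemma~\ref{exchange} is a form of root exchange, cf.~\cite{ggs,ra}.

\subsection{What is used}
We rely on three substantial theorems, stated in \S\ref{whit}: the twisted Satake equivalence~\cite{fl,re}, its derived version~\cite{dlyz}, and the theorem of~\cite{gl}. The last two are cited as preprints. The restriction on the order of $\zeta$ enters only through~\cite{gl}.

\section{A geometric realization of the cohomology ring}

\subsection{The small quantum group}
\label{small}
Let $G$ be an almost simple, simply connected complex group, with maximal torus $T$, maximal unipotent subgroup $N$ and Weyl group $W$. Let $\Lambda$ be the cocharacter lattice of $T$, and let $\Phi\subset\Lambda$ be the set of coroots. This $\Phi$ will be the root system of the quantum group. We write $\alpha_i$ for its simple elements, $\rho$ for the half-sum of $\Phi^+$, and $\check\alpha$ for the root of $G$ attached to $\alpha\in\Phi$. The invariant form on $\Lambda$ is normalized by $(\alpha,\alpha)=2$ for short $\alpha$. Let $d\in\{1,2,3\}$ be the lacing number.

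Fix $c\in\mathbb Q$ and put $\zeta=\exp(\pi\sqrt{-1}c)$. Let $\ell$ be the order of $\zeta^2$, and let $\ell_\alpha$ be the order of $\zeta^{(\alpha,\alpha)}$. We assume
\begin{equation}
\label{assumption}
\ell_\alpha>d\quad\text{for all }\alpha\in\Phi.
\end{equation}
This excludes $\ell=1$ in types $A,D,E$, the values $\ell=1,2,4$ in types $B,C,F$, and the values $\ell=1,2,3,6,9$ in type $G_2$.

We consider the lattices $Q\subset X\subset\Lambda^\sharp$, where $Q$ is spanned by the $\ell_\alpha\alpha$, and
\[\Lambda^\sharp=\{\gamma\in\Lambda:\zeta^{2(\gamma,\mu)}=1\ \forall\mu\in\Lambda\},\qquad
X=\{\gamma\in\Lambda^\sharp:\zeta^{(\gamma,\gamma)}=1\}.\]
Let $H^\sharp$ and $H$ be the connected groups with roots $\ell_\alpha\alpha$, coroots $\check\alpha/\ell_\alpha$, and weight lattices $\Lambda^\sharp$ and $X$ respectively. Their maximal tori are $T^\sharp$ and $T_H$. They have the same simple Lie algebra $\fh$, and Weyl group $W$.

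Let $\fu^+$ and $\fu^-$ be the two halves of the small quantum group. These are the Nichols algebras with generators $E_i$ and $F_i$. An object of the category $\CC$ is a finite-dimensional $\Lambda$-graded space with graded actions of $\fu^\pm$, such that $[E_i,F_j]$ acts in weight $\mu$ by $\delta_{ij}$ times the quantum integer $[\langle\mu,\check\alpha_i\rangle]$ at $\zeta^{(\alpha_i,\alpha_i)/2}$. This is a braided tensor category. It has a one-dimensional object $\BC_\gamma$ for each $\gamma\in\Lambda^\sharp$.

The objects $\BC_\gamma$ with $\gamma\in X$ span a copy of $\Rep(T_H)$ in the M\"uger center of $\CC$. De-equivariantizing gives a finite tensor category, the category of modules over the small quantum group, cf.~\cite{ag,ne}. Its cohomology ring is
\[R=\bigoplus_{\gamma\in X}R_\gamma,\qquad R_\gamma=\Ext^\bullet_\CC(\BC_\gamma,\BC).\]
As the Ext algebra of a tensor unit, $R$ is graded commutative.

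For the usual Hopf algebra $\fu_\zeta$ with generators $E_i,F_i,K_i$, the ring $H^\bullet(\fu_\zeta,\BC)$ is the sum of those $R_\gamma$ for which $\zeta^{(\gamma,\mu)}=1$ for all $\mu\in\Lambda$. If $\zeta$ has odd order, this is all of $R$. In general it is the ring of invariants of a finite subgroup of $T_H$ in $R$.

\subsection{The twisted Whittaker category}
\label{whit}

\subsubsection{Satake equivalence}
Let $\bF=\BC(\!(t)\!)\supset\bO=\BC[\![t]\!]$ and $\Gr=G_\bF/G_\bO$. We use $D$-modules twisted by the $c$-th power of the ample generator of the Picard group of $\Gr$. The twisting is canonically trivial on each orbit $S^\mu=N_\bF t^\mu$. Let $\Sat$ be the monoidal category of bounded holonomic $G_\bO$-equivariant twisted complexes, with unit $\delta$. We use two facts.

\smallskip
(S1) \cite{fl,re}. There is a monoidal equivalence $V\mapsto\IC_V$ from $\Rep(H^\sharp)$ to the heart of $\Sat$. If $V$ is irreducible of highest weight $\gamma$, then $\IC_V$ is the simple object supported on the closure of $G_\bO t^\gamma$. The compactly supported cohomology of $\IC_V$ on $S^\mu$ is $V_\mu$, placed in degree $\sum_{\alpha>0}\langle\mu,\check\alpha\rangle$. This degree is even because $G$ is simply connected.

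\smallskip
(S2) \cite{dlyz}. The functor in (S1) extends to a monoidal equivalence $D^{H^\sharp}_{\rm perf}(\Sym(\fh[-2]))\cong\Sat$. We need only the resulting isomorphism of graded $H^\sharp$-algebras
\[B:=\bigoplus_{V\in{\rm Irr}(H^\sharp)}V^*\otimes\Ext^\bullet_{\Sat}(\delta,\IC_V)\cong\Sym(\fh[-2]).\]

\subsubsection{The unit object}
Let $f\in\fg$ be the sum of the negative simple root vectors, and let $\kappa$ be the Killing form. Put $\psi(x)=\Res\kappa(f,x)\,dt$ for $x\in\fg_\bF$. We also write $\psi$ for the corresponding character of $N_\bF$ and for the function it defines on $S^0$.

Let $\Whit$ be the dg-category of $(N_\bF,\psi)$-equivariant twisted $D$-modules on $\Gr$. The category $\Sat$ acts on it by right convolution. For $\CG\in\Whit$ we write $\CG_\mu$ for the $!$-fiber at $t^\mu$.

Let $E_0\in\Whit$ be the $*$-extension of $\psi^!\exp$ from $S^0$, normalized so that $(E_0)_0=\BC$. Then $(E_0)_\mu=0$ for $\mu\ne0$. An orbit $S^\mu$ supports nonzero Whittaker objects only if $\mu$ is dominant, and no orbit in the boundary of $S^0$ is of this kind. Therefore
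\begin{equation}
\label{fiber}
\Ext^\bullet(E_0,\CG)=H^\bullet(\CG_0),\qquad\CG\in\Whit.
\end{equation}

\subsubsection{Comparison with the quantum group}
The link with \S\ref{small} is the following theorem.

\begin{thm}[Gaitsgory--Lysenko~\cite{gl}]
\label{fle}
Assume~\eqref{assumption}. Then
\[\Whit\otimes_{\Rep(H^\sharp)}\Rep(T^\sharp)\]
is equivalent to the ind-completion of $D^b(\CC)$, and $E_0$ corresponds to the trivial module. This is an equivalence of $\Rep(T^\sharp)$-module categories, where a character $\gamma$ acts on $\CC$ by tensoring with $\BC_\gamma$.
\end{thm}

In~\cite{gl} both sides are identified with factorization modules, and the quantum side is treated in the Betti setting. One passes to $D$-modules by the Riemann--Hilbert correspondence. Our statements are unchanged under $c\mapsto-c$, so the sign convention for the level is immaterial.

\subsection{The main theorem}
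We regard $\rho\in\Lambda\otimes\mathbb Q$ as an infinitesimal character of $\fh$. Let $I_\rho\subset U(\fh)$ be the maximal ideal with this infinitesimal character. The integral roots of $\rho$ correspond to
\[\Phi_\rho=\{\alpha\in\Phi:\ \ell_\alpha\text{ divides }\langle\rho,\check\alpha\rangle\}.\]
Let $W_\rho$ be the Weyl group of $\Phi_\rho$.

A \emph{nilpotent cover} is a homogeneous space $\tO=H/K$ with a finite equivariant map onto a nilpotent orbit $\BO\subset\fh^*$. The ring $\BC[\tO]$ has a unique $H$-invariant grading for which $\fh$ lies in degree $2$.

\begin{thm}
\label{main}
Assume~\eqref{assumption}.

\textup{(a)} There are a nilpotent cover $\tO=H/K\to\BO$ and an isomorphism of algebras $R\cong\BC[\tO]$ that respects the gradings by $\BZ$ and by $X$. The ring $R$ vanishes in odd degrees.

\textup{(b)} For every $V\in\Rep(H)$ we have
\[\dim V^K=\sum_{w\in W}(-1)^w\dim V_{\rho-w\rho}.\]

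\textup{(c)} The closure of $\BO$ is the associated variety of $I_\rho$. Its dimension is $|\Phi|-|\Phi_\rho|$, and its Springer representation is the truncated induction $j_{W_\rho}^W({\rm sign})$.

\textup{(d)} Up to isomorphism, $\tO$ is the only nilpotent cover satisfying \textup{(b)}.
\end{thm}

The proof is completed in \S\ref{proof}.

\subsection{The de-equivariantized Ext algebra}
For $V\in\Rep(H^\sharp)$ put $\fE(V)=\Ext^\bullet(E_0,E_0*\IC_V)$. Composition gives associative products
\[\fE(V)\otimes\fE(V')\to\fE(V\otimes V'),\qquad a\otimes b\mapsto(a*\IC_{V'})\circ b.\]
They make
\[\fE=\bigoplus_{V\in{\rm Irr}(H)}V^*\otimes\fE(V)\]
a graded algebra with an action of $H$. We have $\fE(V)=\Hom_H(V^*,\fE)$ for $V\in\Rep(H)$, and $\fE^H=\BC$. The functor $\CS\mapsto E_0*\CS$ gives an equivariant homomorphism $B\to\fE$.

We call an element of $\fE$ \emph{homogeneous} if it is a weight vector lying in a single cohomological degree.

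\begin{lem}
\label{cocycle}
As a $\BZ\times X$-graded algebra, $\fE$ is the twist of $R$ by a $2$-cocycle $\sigma\colon X\times X\to\BC^\times$. Hence homogeneous elements $a,b$ of degrees $i,j$ and weights $\gamma,\gamma'$ satisfy
\begin{equation}
\label{skew}
ab=(-1)^{ij}\beta(\gamma,\gamma')\,ba,
\end{equation}
where $\beta(\gamma,\gamma')=\sigma(\gamma,\gamma')/\sigma(\gamma',\gamma)$ is an alternating bicharacter.
\end{lem}

\begin{proof}
The object $E_0$ is compact by~\eqref{fiber}. So in the base changed category of Theorem~\ref{fle}, the Ext groups from $E_0\otimes\gamma$ to $E_0$ form the weight space $\fE_\gamma$, and composition is the product of $\fE$. The equivalence identifies this space with $R_\gamma$. Two monoidal structures on the functor $\gamma\mapsto\BC_\gamma$ differ by a $2$-cocycle. Finally, $R$ is graded commutative.
\end{proof}

\subsection{Parity}
\label{parity}
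The group $W$ acts on $\Lambda/Q$ by $w\cdot\mu=w(\mu+\rho)-\rho$. A \emph{parity function} is a map $p\colon\Lambda/Q\to\BZ/2$ such that, for every simple reflection $s_i$,
\begin{equation}
\label{P}
s_i\cdot\mu\ne\mu\quad\Longrightarrow\quad p(s_i\cdot\mu)\neq p(\mu).
\end{equation}

\begin{lem}
Parity functions exist. If $p$ is one, then so are $p+1$ and $p_\gamma(\mu):=p(\mu-\gamma)$ for $\gamma\in\Lambda^\sharp$.
\end{lem}

\begin{proof}
Choose a point $\mu$ in each orbit. Its stabilizer is the Weyl group of $\Phi_\mu=\{\alpha:\ell_\alpha\mid\langle\mu+\rho,\check\alpha\rangle\}$. This is the usual description of an integral Weyl group, applied to $\fh$~\cite[Satz 1.3]{ja}. So each point of the orbit is $w\cdot\mu$ for a unique $w$ with $w\Phi_\mu^+\subset\Phi^+$. Define $p(w\cdot\mu)$ to be the length of this $w$ modulo $2$. If $s_i$ moves $w\cdot\mu$, then $\alpha_i\notin w\Phi_\mu$, so $s_iw\Phi^+_\mu\subset\Phi^+$. This gives~\eqref{P}. The last claim holds because $W$ acts trivially on $\Lambda^\sharp/Q$.
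\end{proof}

We call $\CG\in\Whit$ \emph{$p$-even} if, for every $\mu$, the cohomology of $\CG_\mu$ lies in degrees congruent to $p(\mu)$. Thus $E_0$ is $p$-even whenever $p(0)=0$.

\begin{prop}
\label{even}
Let $\CG$ be $p$-even, and let $V\in\Rep(H^\sharp)$ be irreducible of highest weight $\gamma$. Then $\CG*\IC_V$ is $p_\gamma$-even.
\end{prop}

\begin{proof}
We pass to the affine flag variety $\pi\colon\Fl\to\Gr$. Twistings on $\Fl$ are character sheaves on the central extension of $T$, and $\Waff=\Lambda\rtimes W$ acts on them on the right. Let $\chi$ be the pullback of our twisting. It is trivial on the coroot of the reflection $t^{n\alpha}s_\alpha$ exactly when $\ell_\alpha\mid n$. These are the reflections lying in $W^\circ=Q\rtimes W$.

For $z\in\Waff$, let $\Whit_z$ be the Whittaker category of $\Fl$ with twisting $\chi z$. We regard $p$ as a function on $\Waff/W^\circ=\Lambda/Q$. Call $\CF\in\Whit_z$ \emph{even} if its $!$-fiber $\CF_w$ at each $w\in\Waff$ lies in degrees congruent to $p(wz^{-1})$. Then $\pi^!\CG\in\Whit_1$ is even.

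Let $s$ be a simple affine reflection. Call it \emph{integral} if $zsz^{-1}\in W^\circ$. Let $\theta_s\colon\Whit_z\to\Whit_{zs}$ be convolution with the irreducible kernel supported on the Schubert curve of $s$, shifted so that its generic $!$-fiber is in degree $0$. In the integral case this kernel is smooth of rank one. Otherwise it is the clean extension from the open cell. Let $\BP$ be the line of type $s$ through $w$ and $ws$, and let $\Gamma$ denote the de Rham cohomology of the $!$-restriction. By base change,
\[(\theta_s\CF)_w=\begin{cases}\Gamma(\BP,\CF)&\text{if $s$ is integral},\\ \Gamma(\BP\smallsetminus w,\CF)&\text{otherwise.}\end{cases}\]
In each case the twisting is trivial on the domain of integration.

We claim that $\theta_s$ preserves even objects. Write $\{w,ws\}=\{w_1,w_2\}$, where a root subgroup $U\subset N_\bF$ fixes $w_1$ and acts simply transitively on $\BP\smallsetminus w_1$. There are four cases.

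\smallskip
(i) \emph{$\psi|_U$ is trivial and $s$ is integral.} Both fibers of $\theta_s\CF$ are extensions of $\CF_{w_2}[2]$ by $\CF_{w_1}$. The cosets of $w_1z^{-1}$ and $w_2z^{-1}$ coincide, so the parities are as required.

(ii) \emph{$\psi|_U$ is trivial and $s$ is not integral.} Here $(\theta_s\CF)_{w_1}=\CF_{w_2}[2]$. On $\BP\smallsetminus\{w_1,w_2\}$, in the trivialization over $\BP\smallsetminus w_2$, the complex $\CF$ is a multiple of a nontrivial Kummer system. This has no cohomology, so $(\theta_s\CF)_{w_2}=\CF_{w_1}$. Thus $(\theta_s\CF)_w$ has parity $p(wsz^{-1})=p(w(zs)^{-1})$.

(iii) \emph{$\psi|_U$ is nontrivial and $s$ is integral.} Then $\CF_{w_1}=0$, and the exponential $D$-module on $\BP\smallsetminus w_1$ has no cohomology. Both fibers vanish.

(iv) \emph{$\psi|_U$ is nontrivial and $s$ is not integral.} As in (iii), $\CF_{w_1}=0$ and $(\theta_s\CF)_{w_1}=0$. The product of the exponential and a Kummer system on $\mathbb G_m$ has only $H^1$, of dimension one. Hence $(\theta_s\CF)_{w_2}=\CF_{w_2}[1]$. The reflection attached to $U$ is $r=t^{-\alpha_i}s_i$ for some $i$, and it acts on $\Lambda/Q$ by $\mu\mapsto s_i\cdot\mu$. We have $w_2s=rw_2$. The cosets of $w_2sz^{-1}$ and $w_2z^{-1}$ differ, since $s$ is not integral. By~\eqref{P}, $p(w_2sz^{-1})=p(w_2z^{-1})+1$, as required.

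\smallskip
Now take a reduced expression of the longest element $y$ of $Wt^\gamma W$. By the decomposition theorem, the convolution of the corresponding kernels is a direct sum of shifted simple objects. Its restriction to the open cell has rank one and lies in even degree. So, up to an even shift, it has $\pi^!\IC_V$ as a direct summand. It follows that the object
\[\pi^!\CG*\pi^!\IC_V\in\Whit_y\]
is even. Up to an even shift, this object is $\pi^!(\CG*\IC_V)$ tensored with the cohomology of the flag variety of $G$. Finally, the coset of $t^\mu y^{-1}$ is $\mu-\gamma\in\Lambda/Q$.
\end{proof}

\subsection{Injectivity}
\label{inj}
We write $\CG(V)=\Ext^\bullet(E_0,\CG*\IC_V)$ for $\CG\in\Whit$. In particular, $\CG(\BC)=\Ext^\bullet(E_0,\CG)$.

\begin{lem}
\label{key}
Let $\CG$ be $p$-even, and let $V$ be irreducible. Then the composition map $\CG(\BC)\otimes\fE(V)\to\CG(V)$ is injective.
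\end{lem}

\begin{proof}
Complete the evaluation morphism to a triangle
\begin{equation}
\label{triangle}
\CG(\BC)\otimes E_0\to\CG\to\CQ.
\end{equation}
By~\eqref{fiber}, we have $\CQ_0=0$ and $\CQ_\mu=\CG_\mu$ for $\mu\neq0$. So all three terms are $p$-even. After convolution with $\IC_V$, all three are $p_\gamma$-even by Proposition~\ref{even}. Their fibers at $0$ therefore lie in degrees of the same parity, and the connecting maps in the long exact sequence vanish.
\end{proof}

\begin{prop}
\label{products}
Let $V_1,V_2,V_3\in\Rep(H)$ be irreducible.

\textup{(a)} The product $\fE(V_1)\otimes\fE(V_2)\to\fE(V_1\otimes V_2)$ is injective.

\textup{(b)} Inside $\fE(V_1\otimes V_2\otimes V_3)$, the images of
\[\fE(V_1\otimes V_2)\otimes\fE(V_3)\quad\text{and}\quad\fE(V_1)\otimes\fE(V_2\otimes V_3)\]
intersect in the image of $\fE(V_1)\otimes\fE(V_2)\otimes\fE(V_3)$.
\end{prop}

\begin{proof}
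The object $\CG=E_0*\IC_{V_1}$ is even for some parity function, and (a) is Lemma~\ref{key} for this object.

For (b), let $\CQ$ be as in~\eqref{triangle}, and abbreviate tensor products of the $V_i$ to $V_{12}$, $V_{23}$, $V_{123}$. We have a commutative diagram whose rows are exact in the middle:
\[\begin{array}{ccccc}
\fE(V_1)\otimes\fE(V_2)\otimes\fE(V_3)&\to&\fE(V_{12})\otimes\fE(V_3)&\to&\CQ(V_2)\otimes\fE(V_3)\\
\downarrow&&\downarrow&&\downarrow\\
\fE(V_1)\otimes\fE(V_{23})&\to&\fE(V_{123})&\to&\CQ(V_{23}).
\end{array}\]
The object $\CQ*\IC_{V_2}$ is even for some parity function, by Proposition~\ref{even}. So the right vertical arrow is injective by Lemma~\ref{key}. Suppose an element of $\fE(V_{12})\otimes\fE(V_3)$ maps into the image of $\fE(V_1)\otimes\fE(V_{23})$. Then it dies in $\CQ(V_{23})$, hence in $\CQ(V_2)\otimes\fE(V_3)$. It therefore comes from the upper left corner.
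\end{proof}

\subsection{Finiteness}
Let $\CS$ be a bounded holonomic $G_\bO$-equivariant complex on $\Gr$, with any twisting. For $Z\subset S^0$, let $\Gamma_\psi(Z,\CS)$ be the de Rham cohomology of the $!$-restriction of $\CS\otimes^!\psi^!\exp$ to $Z$. Let $\CS'$ denote the transform of $\CS$ under inversion in $G_\bF$. Base change gives
\begin{equation}
\label{integral}
(E_0*\CS)_0=\Gamma_\psi(S^0,\CS'),\qquad\CS\in\Sat.
\end{equation}

\begin{lem}
\label{exchange}
There is a finite-dimensional closed subvariety $Y\subset S^0$ such that $\Gamma_\psi(Y,\CS)\to\Gamma_\psi(S^0,\CS)$ is an isomorphism for every $\CS$ as above.
\end{lem}

\begin{proof}
Let $\fg=\bigoplus\fg_k$ be the grading by height. For $\tau>0$, assign to $\fg_kt^n$ the degree $k+\tau(k+n)$. The functional $\psi$ is supported in degree $1$. Let $U_\tau\supset U_\tau^+$ be the pro-unipotent subgroups of $G_\bF$ corresponding to degrees $\geq\frac12$ and $>\frac12$. Let $Y_\tau\supset Y^+_\tau$ be their orbits through the base point.

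If $n<0$ and the degree is at least $\frac12$, then $k\geq1$. Hence $Y_\tau$ is also an orbit of $U_\tau\cap N_\bF$, and it is a finite-dimensional closed affine space in $S^0$. As $\tau$ decreases to $0$, these spaces increase and exhaust $S^0$. They jump only finitely often on any interval $[\epsilon,1]$, and $Y_\tau^+=Y_{\tau'}$ for $\tau'$ slightly larger than $\tau$. We take $Y=Y_1$. Since $\CS$ has finite-dimensional support, it suffices to show that $\Gamma_\psi(Y_\tau^+,\CS)\to\Gamma_\psi(Y_\tau,\CS)$ is an isomorphism.

Let $L$ be the sum of the spaces $\fg_kt^n$ of degree $\frac12$ with $n<0$. The quotient by $U^+_\tau$ is a map $r\colon Y_\tau\to L$ with $r^{-1}(0)=Y^+_\tau$. Let $0\neq b\in L$. Since ${\rm ad}f$ is injective on $\fg_k$ for $k\geq1$, there is $x\in\fg_\bO$ of degree $\frac12$ with $\psi([x,b])\neq0$. The group $\exp(\BC x)\subset U_\tau\cap G_\bO$ preserves $r^{-1}(b)$. We claim that
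\[\psi(\exp(ux)y)=\psi(y)+u\,\psi([x,b]),\qquad y\in r^{-1}(b),\ u\in\BC.\]

Indeed, $\psi([L,L])=0$, because $[L,L]$ involves only powers $t^n$ with $n\le-2$. So $\psi\circ\log$ is a character of $(U_\tau\cap N_\bF)U^+_\tau$, trivial on the stabilizer of the base point. The function $\psi$ on $Y_\tau$ is thus equivariant for this group. Write $y=g\cdot1$ with $g\in U_\tau\cap N_\bF$. Then $\exp(ux)y=vy$, where $v$ is the commutator of $\exp(ux)$ and $g$. The logarithm of $v$ is $u[x,b]$ plus terms of degree greater than $1$. This proves the claim.

The twisting is trivial on $Y_\tau$, equivariantly for $U_\tau$, and $\CS$ is equivariant under $\exp(\BC x)$. So the integrand on $r^{-1}(b)$ is $\mathbb G_a$-equivariant against a nontrivial character, and $\Gamma_\psi(r^{-1}(b),\CS)=0$. The direct image of the integrand under $r$ is therefore supported at $0$, which proves the lemma.
\end{proof}

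\begin{prop}
\label{finite}
The algebra $\fE$ is a finitely generated right $B$-module.
\end{prop}

\begin{proof}
For $\CF\in\Sat$ consider the right $B$-module
\[M(\CF)=\bigoplus_{V\in{\rm Irr}(H^\sharp)}V^*\otimes\Ext^\bullet_{\Sat}(\delta,\CF*\IC_V).\]
We have $M(\IC_{V'})=V'\otimes B$. The objects $\IC_{V'}$ generate $\Sat$ under shifts and cones, and $B$ is Noetherian by (S2). So every $M(\CF)$ is finitely generated.

Let $E_Y$ be the direct image of the restriction of $\psi^!\exp$ to $Y$. Its $*$-average $\CF$ over $G_\bO$ is bounded and holonomic, because $Y$ is finite-dimensional. Thus $\CF\in\Sat$. By adjunction, Lemma~\ref{exchange}, \eqref{integral} and~\eqref{fiber},
\[\Ext^\bullet_{\Sat}(\delta,\CF*\CS)=\Ext^\bullet(\delta,E_Y*\CS)=\Ext^\bullet(E_0,E_0*\CS),\]
naturally in $\CS\in\Sat$. Hence $\fE$ is the direct summand of $M(\CF)$ indexed by ${\rm Irr}(H)$.
\end{proof}

\subsection{Euler characteristic}

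\begin{lem}
\label{euler}
The space $\fE(V)$ is finite-dimensional, with Euler characteristic $\sum_{w\in W}(-1)^w\dim V_{\rho-w\rho}$.
\end{lem}

\begin{proof}
Finite-dimensionality follows from~\eqref{integral}. Attach to a regular holonomic complex $\CS$, twisted or not, the constructible function $\chi_\CS$ given by the Euler characteristics of its fibers. The Euler characteristic of $\Gamma_\psi(S^0,\CS)$ is the Euler integral of $\chi_\CS$ over $S^0$, minus its integral over a generic fiber of $\psi$. So it depends only on $\chi_\CS$, and it does so linearly.

The function $\chi_{\IC_V}$ is $G_\bO$-invariant. The only $T$-fixed point of $S^\mu$ is $t^\mu$, so (S1) gives $\chi_{\IC_V}(t^\mu)=\dim V_\mu$. The same holds for the untwisted sheaves $\IC^\lambda$. They correspond to the irreducible representations $L^\lambda$ of the ordinary dual group, whose root system is $\Phi$.

The character of $V^*$ is a $W$-invariant element of $\BZ[\Lambda]$, so we can write $\ch V^*=\sum m_\lambda\ch L^\lambda$. Then
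\[\chi_{\IC'_V}=\sum m_\lambda\chi_{\IC^\lambda}.\]
By the geometric Casselman--Shalika formula~\cite{fgv}, $\Gamma_\psi(S^0,\IC^\lambda)$ is $\BC$ for $\lambda=0$ and vanishes otherwise. So the Euler characteristic of $\fE(V)$ is $m_0$. Weyl's formula gives $m_0=\sum_w(-1)^w\dim V_{w\rho-\rho}$. Finally, $w\rho-\rho$ is $W$-conjugate to $\rho-w^{-1}\rho$.
\end{proof}

\subsection{Reconstruction of the homogeneous space}
\label{inv}

\begin{lem}
\label{domain}
The algebra $\fE$ is a domain and vanishes in odd degrees.
\end{lem}

\begin{proof}
By Proposition~\ref{products}(a), the product of two nonzero $H$-stable subspaces of $\fE$ is nonzero. By Proposition~\ref{finite}, $\fE$ is right Noetherian. So it has finitely many minimal primes, and some product of them is zero. They are $H$-stable because $H$ is connected. Hence one of them is zero, and $\fE$ is prime.

If $a,b$ are homogeneous and $ab=0$, then $a\fE b=0$ by~\eqref{skew}, so $a=0$ or $b=0$. The group $\BZ\times X$ can be ordered, so comparing leading terms shows that $\fE$ is a domain. A homogeneous element of odd degree has square zero by~\eqref{skew}, and hence vanishes.
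\end{proof}

\begin{lem}
\label{untwist}
The algebra $R$ is isomorphic to the twist of $\fE$ by a $2$-cocycle that depends only on the central characters of $H$.
\end{lem}

\begin{proof}
We may assume $\fE\neq\BC$. Since $\fE^H=\BC$ and $\fh$ is simple, $\fh$ then acts faithfully. Let $e\in\fh$ be a root vector with root $\eta$. It acts by a locally nilpotent derivation. Choose a homogeneous $b$, of weight $\gamma'$, with $eb\ne0$.

Let $a\neq0$ be homogeneous of weight $\gamma$. We claim that $\beta(\gamma,\eta)=1$. Since $\beta(\eta,\eta)=1$, we may replace $a$ by its last nonzero iterate under $e$, and so assume $ea=0$. Applying $e$ to~\eqref{skew} gives $a(eb)=\beta(\gamma,\gamma')(eb)a$. On the other hand, \eqref{skew} itself gives $a(eb)=\beta(\gamma,\gamma'+\eta)(eb)a$. The claim follows from Lemma~\ref{domain}.

Let $X'\supset Q$ be the group generated by the weights of $\fE$. We have shown that $\beta|_{X'}$ descends to $X'/Q$. For a finitely generated abelian group, $\BC^\times$-valued $2$-cocycles modulo coboundaries are classified by their commutator bicharacters. So $\sigma|_{X'}$ is cohomologous to a cocycle inflated from $X'/Q$.
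\end{proof}

Such a twist preserves the $H$-action, the $B$-module structure and both parts of Proposition~\ref{products}. We use it to transport these structures to $R$, and we write $R(V)=\Hom_H(V^*,R)$. Thus $R$ is a commutative domain, finite over $B=\BC[\fh^*]$, with $R^H=\BC$.

\begin{prop}
\label{cover}
There is a nilpotent cover $\tO=H/K$ with $R=\BC[\tO]$.
\end{prop}

\begin{proof}
The invariants of positive degree in $B$ map to zero in $R$. So the image of the finite map $\Spec R\to\fh^*$ is an irreducible closed $H$-stable subset of the nilpotent cone. It is therefore the closure of an orbit $\BO$.

Let $\tO$ be the preimage of $\BO$. It is reduced, irreducible and finite over $\BO$. Every $H$-orbit in it has dimension $\dim\BO$, so $\tO$ is a single orbit $H/K$. Its complement in $\Spec R$ has codimension at least $2$. Hence $\widetilde R=\BC[\tO]$ is the normalization of $R$. The conductor $J=\{u\in R:u\widetilde R\subset R\}$ is a nonzero $H$-stable ideal.

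Evaluation at the base point identifies $\widetilde R(V)=\Hom_H(V^*,\widetilde R)$ with $V^K\subset V$. It turns products into tensor products. Let $V$ be irreducible and let $a\in\widetilde R(V)$. Choose an irreducible $V_1$ and a nonzero $u\in\Hom_H(V_1^*,J)$. Then
\[u\otimes a\in R(V_1\otimes V),\qquad a\otimes u\in R(V\otimes V_1).\]
By Proposition~\ref{products}(b),
\[u\otimes a\otimes u\in R(V_1)\otimes R(V)\otimes R(V_1)\subset V_1\otimes V\otimes V_1.\]
Since $u\ne0$, we conclude that $a\in R(V)$. Thus $R=\widetilde R$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
\label{proof}
Part (a) follows from Proposition~\ref{cover} and Lemma~\ref{domain}. The space $R(V)=V^K$ lies in even degrees, so Lemma~\ref{euler} gives (b).

For (c) and (d) we use the following fact~\cite{av}. The class of an $H$-equivariant coherent sheaf on the nilpotent cone, in the Grothendieck group, is determined by the $H$-multiplicities of its global sections. The class of a sheaf determines its support. It also determines the isotropy representation over an orbit open in the support, up to semisimplification.

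\smallskip
\emph{Proof of} (c). The weight $\rho$ is regular and dominant for $\fh$. Write $M(\lambda)$ and $L(\lambda)$ for the Verma module and the simple module of $\fh$ with infinitesimal character $\lambda$, in the shifted parametrization. We have
\[\ch L(\rho)=\sum_{w\in W_\rho}(-1)^w\ch M(w\rho),\]
see~\cite{ja}. The Bernstein--Gelfand equivalence~\cite{bg} takes the bimodule $U(\fh)/I_\rho$ to $L(\rho)$. So the multiplicity of $V$ in $U(\fh)/I_\rho$ is $\dim\Hom(V\otimes M(\rho),L(\rho))$. The module $V\otimes M(\rho)$ is projective, and $\dim\Hom(V\otimes M(\rho),M(\lambda))=\dim V_{\lambda-\rho}$. The multiplicity is therefore
\[\sum_{w\in W_\rho}(-1)^w\dim V_{w\rho-\rho}.\]

If the weights of $V$ lie in $Q$, this is the sum in (b), because $W_\rho=\{w:\rho-w\rho\in Q\}$. Hence ${\rm gr}\,U(\fh)/I_\rho$ has the same multiplicities as the invariants of the center of $H$ in $R$. These two sheaves thus have the same support, namely $\overline\BO$. The dimension and the Springer representation are given by Joseph's description of the associated variety~\cite{jo}, applied to a maximal ideal with regular infinitesimal character.

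\smallskip
\emph{Proof of} (d). By the fact quoted above, two nilpotent covers satisfying (b) cover the same orbit and give the same permutation character of $\Pi=\pi_1(\BO)$. We must check that a subgroup of $\Pi$ is determined up to conjugacy by this character. Equivalently, it should be determined by the sizes of its intersections with the conjugacy classes.

By~\cite[\S\S6.1, 8.4]{cm}, the group $\Pi$ is abelian, or is one of $S_3$, $S_3\times\BZ/2$, $S_4$, $S_5$, or is a central extension of an elementary abelian $2$-group by a group $\langle z\rangle$ of order $2$. The abelian case is clear. In the four listed groups, nonconjugate subgroups of equal order meet different sets of conjugacy classes.

In the last case, let $K_1,K_2$ have the same permutation character. They contain the same central elements. If they contain $z$, they are normal and hence equal. Otherwise they have the same image in $\Pi/\langle z\rangle$, so $K_2=\{k\epsilon(k):k\in K_1\}$ for a homomorphism $\epsilon\colon K_1\to\langle z\rangle$ that is trivial on central elements of $\Pi$. The commutator pairing on $\Pi/Z(\Pi)$ is nondegenerate, so $\epsilon=[g,\cdot\,]$ for some $g\in\Pi$. Then $K_2=gK_1g^{-1}$. \hfill$\Box$

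\section{Complements}

\subsection{Singularities}
The affinization of a nilpotent cover is a conical symplectic singularity, see~\cite{lmm}. This gives the following.

\begin{cor}
Under~\eqref{assumption}, the ring $R$ is a normal Gorenstein domain of dimension $|\Phi|-|\Phi_\rho|$, and $\Spec R$ has symplectic singularities.
\end{cor}

\begin{rem}
The action of $H$ on $R$ used above comes from geometry. We do not claim that it coincides with the action induced by the quantum Frobenius. The two actions have the same character in each degree, so they define isomorphic graded $H$-modules.
\end{rem}

\subsection{Simply laced types}
Here $\ell_\alpha=\ell$ for all $\alpha$. After rescaling, $\fh$ has root system $\Phi$ and the infinitesimal character becomes $\rho/\ell$. For a representation $V$ of the adjoint group, Theorem~\ref{main}(b) reads
\[\dim V^K=\int{\rm tr}(g^\ell,V)\,dg,\]
the integral being taken over a compact form. So the multiplicities in $R$ are the higher Frobenius--Schur indicators. The orbits $\BO$ are those that Gao and Tsai attach to theta representations and tabulate in~\cite{gt}.

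\subsubsection{Type $A_{n-1}$}
Write $n=a\ell+b$ with $0\le b<\ell$. Then $\BO$ has Jordan type $(\ell^a,b)$. If $\ell$ does not divide $n$, then $\rho-w\rho\in X$ forces $w\in W_\rho$. So the center of $H$ acts trivially on $R$. In type $A$ there are no nontrivial covers equivariant for the adjoint group, and thus $R=\BC[\overline\BO]$. This holds for even $\ell$ as well as odd $\ell$.

\subsubsection{Type $E_8$}
For the smallest values of $\ell$ we obtain:
\[\begin{array}{c|cccc}
\ell&2&3&4&5\\ \hline
\dim\BO&128&168&188&200\\
\BO&4A_1&2A_2+2A_1&2A_3&A_4+A_3
\end{array}\]
These four orbits are simply connected, so $R=\BC[\BO]$. They are rigid, so $R$ is not the ring of functions on the cotangent bundle of a partial flag variety, in contrast with the generic answer of~\cite{bnpp}.

For $\ell=2$, every irreducible representation of $E_8$ has indicator $1$ and hence occurs exactly once in $R$. This agrees with the theorem of Adams, Huang and Vogan~\cite{ahv} on the model orbit.

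\end{document}
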